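\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mc}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\KM}{\mathsf{M}}
\newcommand{\KU}{\mathsf{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[The sharp gap bound for parabolic double phase systems]{Gradient bounds and finite time blow-up for parabolic double phase systems: sharpness of the interpolative gap bound}
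\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 35B65; Secondary 35B44, 35K40, 35K55, 35K65}
\keywords{degenerate parabolic systems, double phase problems, Lipschitz regularity, gap bound, blow-up}

\begin{abstract}
We prove gradient bounds for parabolic double phase systems
\[
u_t-\dv\bigl(\bA(Du)+a(x,t)\bB(Du)\bigr)=0\qquad\text{in }\Omega_T,
\]
where $\bA$ and $\bB$ have $p$- and $q$-growth, $2\le p<q$, and $0\le a\in C^{\alpha,\alpha/2}$. Each phase is assumed to be regular on its own, but the two need not share any structure. Solutions in $C([0,T];L^s)$, $2\le s<\infty$, have locally bounded gradient if $q\le p+s\alpha/(n+s)$, and bounded solutions do if $q<p+\alpha$. For $p=2$ both conditions are also necessary, in every dimension. In particular, $q\le 2+2\alpha/(n+2)$ is the exact range for energy solutions, and beyond it smooth solutions become unbounded in finite time. At $q=2+\alpha$ the answer depends on the structure: bounded solutions of the prototype system have bounded gradient, while an arbitrarily small rotation of its linear phase can produce a discontinuity.
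\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

This paper concerns the boundedness of the spatial gradient of solutions to
\begin{equation}\label{eq:main}
u_t-\dv\bigl(\bA(Du)+a(z)\bB(Du)\bigr)=0\qquad\text{in }\Omega_T:=\Omega\times(0,T).
\end{equation}
Here $\Omega\subset\mr^n$ is bounded and open, $n\ge2$, $u$ takes values in $\mr^N$, and the vector fields $\bA,\bB:\mr^{Nn}\to\mr^{Nn}$ are homogeneous of degrees $p-1$ and $q-1$, with $2\le p<q$. The coefficient $a\ge0$ is bounded, and for some $\alpha\in(0,1]$ it satisfies
\[
|a(z_1)-a(z_2)|\le[a]_\alpha\max\bigl\{|x_1-x_2|,|t_1-t_2|^{\frac12}\bigr\}^\alpha,\qquad z_i=(x_i,t_i).
\]
We write $a\in C^{\alpha,\alpha/2}$ and $\Psi(z,y):=y^p+a(z)y^q$. The prototype is
\begin{equation}\label{eq:proto}
u_t-\dv\bigl(|Du|^{p-2}Du+a(z)|Du|^{q-2}Du\bigr)=0.
\end{equation}

The stationary problem goes back to Zhikov \cite{Zh}, and there the role of the gap $q-p$ is well understood. Colombo and Mingione \cite{CM1,CM2} and Baroni, Colombo and Mingione \cite{BCM} proved gradient regularity for $q/p\le1+\alpha/n$, and for $q\le p+\alpha$ in the case of bounded scalar minimizers. Counterexamples beyond these ranges are given in \cite{ELM}.

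The parabolic theory has produced different bounds. Kim, Kinnunen and Moring \cite{KKM} obtained gradient higher integrability for
\begin{equation}\label{eq:KKM}
q\le p+\frac{2\alpha}{n+2},
\end{equation}
see also \cite{KKS,HO}. For bounded solutions $q\le p+\alpha$ suffices \cite{KO1,CGK}, and Kim and Oh \cite{KO1} connected the two cases through the condition
\begin{equation}\label{eq:gap}
u\in C([0,T];L^s(\Omega,\mr^N)),\qquad q\le p+\frac{s\alpha}{n+s}.
\end{equation}
Kim, Oh and Sen \cite{KOS} carried this scale over to general Young functions and moduli of continuity. Beyond higher integrability, there are Calder\'on--Zygmund estimates \cite{K}, H\"older continuity of bounded scalar solutions \cite{KMS}, and gradient bounds in two special situations. Sen and Siltakoski \cite{SS} treat bounded scalar solutions when $a$ is Lipschitz in space and satisfies a monotonicity condition in time, and Oh \cite{Oh} treats \eqref{eq:proto} with $a=a(t)$. The latter paper records that none of the parabolic gap bounds is known to be sharp.

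We show that \eqref{eq:gap} gives a bounded gradient, and that for $p=2$ it is exactly the range in which this holds. Since autonomous systems can already have singular solutions, a gradient bound requires some assumption on $\bA$ and $\bB$. We ask only that each phase be regular by itself. All cylinders are backward in time, $Q_r(z_0):=B_r(x_0)\times(t_0-r^2,t_0)$ and $Q_r:=Q_r(0)$.

\begin{definition}\label{def:phase}
Let $m\ge2$. A continuous map $\mathbf F:\mr^{Nn}\to\mr^{Nn}$ is a \emph{regular $m$-phase} if the following conditions hold.
\begin{enumerate}
\item $\mathbf F$ is positively homogeneous of degree $m-1$, it is $C^1$ away from the origin, and $\partial\mathbf F(\xi)\eta\cdot\eta>0$ for $\xi,\eta\ne0$.
\item For every $K$ there are a number $M$ and a modulus of continuity $\varpi$ with the following property. Every weak solution $w\in L^\infty(-1,0;L^2(B_1))\cap L^m(-1,0;W^{1,m}(B_1))$ of $w_t=\dv\mathbf F(Dw)$ with $\iint_{Q_1}|Dw|^m\,dz\le K$ satisfies
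\[
\sup_{Q_{1/2}}|Dw|\le M,\qquad\operatorname*{osc}_{Q_\rho}Dw\le\varpi(\rho)\quad\text{for }\rho\le\tfrac12.
\]
\end{enumerate}
\end{definition}

The field $|\xi|^{m-2}\xi$ is a regular $m$-phase by the theorem of DiBenedetto and Friedman, see \cite[Chapters VIII and IX]{DiB}. After a linear change of variables, so is the $m$-Laplacian of any constant metric on $\mr^n$. Every linear $\mathbf F$ with $\mathbf F(\xi)\cdot\xi>0$ for $\xi\neq0$ is a regular $2$-phase. The two phases in \eqref{eq:main} may be chosen independently from this list. In general the frozen fields $\bA+a(z_0)\bB$ then have no Uhlenbeck structure, and there is no regularity theory for them to which one could compare.

\begin{definition}\label{def:weak}
A \emph{weak solution} to \eqref{eq:main} is a distributional solution
\[
u\in C([0,T];L^2(\Omega,\mr^N))\cap L^p(0,T;W^{1,p}(\Omega,\mr^N))\quad\text{with}\quad\Psi(\cdot,|Du|)\in L^1(\Omega_T).
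\]
\end{definition}

This is the natural energy class; we do not assume $Du\in L^q$.

\begin{theorem}\label{thm:lip}
Let $\bA$ be a regular $p$-phase, let $\bB$ be a regular $q$-phase, and let $u$ be a weak solution to \eqref{eq:main}. Suppose that either
\begin{enumerate}
\item \eqref{eq:gap} holds for some $s\in[2,\infty)$, or
\item $u\in L^\infty(\Omega_T,\mr^N)$ and $q<p+\alpha$.
\end{enumerate}
Then $Du\in L^\infty(\Omega'\times(t_1,T),\mr^{Nn})$ for all $\Omega'\Subset\Omega$ and $t_1\in(0,T)$. In particular, under \eqref{eq:KKM} this holds for every weak solution.
\end{theorem}

For the converse we identify $\mr^2$ with $\mc$ and consider
\begin{equation}\label{eq:complex}
u_t-\zeta\Delta u-\dv\bigl(a(z)|Du|^{q-2}Du\bigr)=0,\qquad\zeta\in\mc,\quad\re\zeta>0.
\end{equation}
This is a strictly monotone system of the form \eqref{eq:main} with $p=N=2$, and both of its phases are regular.

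\begin{theorem}\label{thm:blow}
Let $0\le\sigma<n/2$ and $(1+\sigma)(q-2)\ge\alpha$. There exist $\zeta$, a nonnegative $a\in C^{\alpha,\alpha/2}$, a real number $\tau\ne0$ and a weak solution $u$ to \eqref{eq:complex} in $B_1\times(-1,0)$ such that $u$ is smooth in $(\overline B_1\times[-1,0])\setminus\{(0,0)\}$, $Du$ is unbounded near $(0,0)$, and
\[
|u(x,t)|\le c\bigl(|x|+|t|^{\frac12}\bigr)^{-\sigma},\qquad u(0,t)=|t|^{-\frac\sigma2-i\tau}.
\]
In particular, the following statements hold.
\begin{enumerate}
\item If $2\le s<\infty$ and $q>2+\frac{s\alpha}{n+s}$, there is such a solution which belongs to $C([-1,0];L^s(B_1))$ and is unbounded near $(0,0)$.
\item If $q\ge2+\alpha$, there is such a solution which is bounded and has no limit at $(0,0)$. In this case $|\arg\zeta|$ can be taken arbitrarily small.
\end{enumerate}
\end{theorem}

Thus, for $p=2$ and $N\ge2$, the conclusion of Theorem \ref{thm:lip} holds for all regular phases and all coefficients \emph{if and only if} the stated inequality for $q$ holds. (For $N>2$, add zero components.) Our last result shows that the rotation in Theorem \ref{thm:blow}(2), however small, is essential.

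\begin{theorem}\label{thm:proto}
Let $p=2$, $q=2+\alpha$ and $N\ge1$. Every bounded weak solution to \eqref{eq:proto} satisfies the conclusion of Theorem \ref{thm:lip}.
\end{theorem}

\begin{remark}
The blow-up is a vectorial effect, since scalar solutions are locally bounded for $q<p(n+2)/n$ by \cite{KO2}. Also, the solution in Theorem \ref{thm:blow}(2) with $q=2+\alpha$ satisfies the assumptions of the higher integrability theorem for bounded solutions in \cite{KOS}. Those assumptions therefore do not imply continuity, even for two regular phases.
\end{remark}

\begin{remark}
Our results have the following limits. Necessity is proved only for $p=2$ and with a non-variational phase, and we do not know whether \eqref{eq:gap} is optimal for $p>2$. It is necessity for boundedness of the gradient, not for higher integrability. We do not settle the endpoint $q=p+\alpha$ for bounded solutions of \eqref{eq:proto} when $p>2$. Finally, general Young functions are not covered.
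\end{remark}

The key to Theorem \ref{thm:lip} is that the frozen systems can be avoided. At a gradient level $\lambda$, the two phases have comparable weight only if $a(z_0)\lambda^{q-p}$ lies in a fixed compact subset of $(0,\infty)$. Multiplying $\lambda$ by a constant if necessary, we may thus assume that one phase dominates. We keep this $\lambda$ at all smaller scales. At each step, either the gradient stays below the level $\lambda$, or the solution comes close to a nondegenerate affine map and linearization takes over. The argument borrows from the theory of asymptotically regular problems \cite{CE,Bo}, from the exit time arguments of \cite{KuM}, and from parabolic partial regularity \cite{DMS}.

Theorem \ref{thm:blow} uses the $q$-phase as a highly conducting wall around a cavity of radius $|t|^{1/2}$. If $\zeta$ is nearly imaginary, the solution in the cavity behaves like a quantum particle in a shrinking box, cf.\ \cite{BK}, and its $L^2$-mass is compressed with almost no loss. Singular solutions of linear equations with complex measurable coefficients were constructed by Frehse and Meinel \cite{FM}, by Mooney \cite{Mo}, and by Auscher, Egert and Kosmala \cite{AEK}. We take the spiraling self-similar ansatz from \cite{Mo}, where rates close to the energy rate are already reached. The additional requirement here is that the imaginary part of the coefficient be constant. All of the variation must come from one nonnegative scalar function, supported where the gradient does not vanish.

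Section \ref{sec:prelim} contains the normalization and the energy lemmas, and Section \ref{sec:excess} the excess decay estimates. The self-similar profiles are built in Section \ref{sec:profile}. Section \ref{sec:osc} reduces the oscillation of solutions to the prototype, and the three theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim} and \ref{sec:excess} we fix regular phases $\bA,\bB$ and an exponent $s\in[2,\infty]$ with
\begin{equation}\label{eq:gap2}
(q-p)\Bigl(1+\frac ns\Bigr)\le\alpha.
\end{equation}
Constants may depend on $n,N,p,q,s,\alpha,\bA,\bB$, and further dependencies are indicated. For a cylinder $Q=B\times I$ we write $\|f\|_{s,Q}:=\operatorname{ess\,sup}_{t\in I}\|f(\cdot,t)\|_{L^s(B)}$. Affine maps $\ell$ depend on $x$ only.

\subsection{Normalized solutions}
A \emph{normalized solution} is a distributional solution of
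\begin{equation}\label{eq:norm}
v_t=\dv\cA(z,Dv)\quad\text{in }Q_1,\qquad\cA(z,\xi):=\mu\bA(\xi)+b(z)\bB(\xi),
\end{equation}
with $\|v\|_{s,Q_1}<\infty$ and $|Dv|^p+b|Dv|^q\in L^1(Q_1)$, where
\begin{equation}\label{eq:mub}
0\le\mu\le1,\qquad b\ge0,\qquad b(0)=1-\mu,\qquad[b]_\alpha\le\tfrac14.
\end{equation}
Note that $\frac12\le\mu+b\le2$. We write $v\in\cS(\delta,\kappa)$ if in addition
\[
[b]_\alpha\le\delta\qquad\text{and}\qquad[b]_\alpha\|v\|_{s,Q_1}^{q-p}\le\kappa.
\]
For $\rho\le1$, the function $v_\rho(x,t):=\rho^{-1}v(\rho x,\rho^2t)$ is a normalized solution with the same $\mu$, and $\|v_\rho\|_{s,Q_1}\le\rho^{-1-n/s}\|v\|_{s,Q_1}$. Hence \eqref{eq:gap2} gives
\begin{equation}\label{eq:scale}
v\in\cS(\delta,\kappa)\quad\Longrightarrow\quad v_\rho\in\cS(\rho^\alpha\delta,\kappa).
\end{equation}
We set $e(z,y):=y^2+\mu y^p+b(z)y^q$ and define the excess
\[
E_\rho(v,\ell):=\operatorname*{ess\,sup}_{-\rho^2<t<0}\fint_{B_\rho}\frac{|v-\ell|^2}{\rho^2}\,dx+\fint_{Q_\rho}e(z,|Dv-D\ell|)\,dz,
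\]
so that $E_\rho(v,\ell)=E_1(v_\rho,\ell_\rho)$. For $P\in\mr^{Nn}$ let
\[
W_P(z,y):=\bigl[\mu(|P|+y)^{p-2}+b(z)(|P|+y)^{q-2}\bigr]y^2.
\]
Integrating $\partial\bA$ and $\partial\bB$ along segments gives, with $y=|\xi-P|>0$,
\begin{equation}\label{eq:mono}
\begin{gathered}
(\cA(z,\xi)-\cA(z,P))\cdot(\xi-P)\ge c^{-1}W_P(z,y),\\
|\cA(z,\xi)-\cA(z,P)|\le c\,W_P(z,y)/y.
\end{gathered}
\end{equation}
Since $\mu+b\ge\frac12$, we have $y^p\le2e(z,y)$ and, for every $\eta\in(0,1]$,
\begin{equation}\label{eq:eW}
e(z,y)\le3\eta^{2-q}W_P(z,y)+\eta^2.
\end{equation}
The last term can be omitted if $|P|\ge\eta$.

\begin{lemma}\label{lem:interp}
There are $c,\beta>0$ such that for $R\in[\frac12,1]$, $\ve\in(0,1]$, $m\in\{p,q\}$ and all $f\in W^{1,p}(B_R,\mr^N)$ for which the right-hand sides are finite,
\begin{align}
\|f\|_{L^m}^m&\le\ve\|Df\|_{L^m}^m+c\ve^{-\beta}\|f\|_{L^2}^m,\label{eq:int1}\\
\|f\|_{L^q}^q&\le\|f\|_{L^s}^{q-p}\bigl(\ve\|Df\|_{L^p}^p+c\ve^{-\beta}\|f\|_{L^2}^p\bigr).\label{eq:int2}
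\end{align}
Moreover, let $v\in\cS(\delta,\kappa)$, $|D\ell|\le M$ and $E:=E_1(v,\ell)\le K$. Then, with $c=c(M,K)$,
\begin{equation}\label{eq:int3}
\iint_{Q_1}b|v-\ell|^q\,dz\le c(\ve+\delta+\kappa)E+c\ve^{-\beta}\|b\|_{L^\infty}E^{\frac q2}.
\end{equation}
\end{lemma}

\begin{proof}
H\"older's inequality gives $\|f\|_{L^q}^q\le\|f\|_{L^s}^{q-p}\|f\|_{L^{p_1}}^p$, where $p/p_1=1-(q-p)/s$. By \eqref{eq:gap2} we have $(q-p)/s<p/n$, that is, $1/p_1>1/p-1/n$. So \eqref{eq:int1} and \eqref{eq:int2} follow from the Gagliardo--Nirenberg and Young inequalities.

For \eqref{eq:int3} put $f=v-\ell$. Since $E\le K$ and $s\ge2$, we have $\sup_{B_1}|\ell|\le c(1+\|v\|_{s,Q_1})$, and thus $[b]_\alpha\|f\|_{s,Q_1}^{q-p}\le c(\delta+\kappa)$. On each time slice, $b\le\inf_{B_1}b(\cdot,t)+2[b]_\alpha$. We estimate the contribution of the first summand by \eqref{eq:int1} with $m=q$, and that of the second by \eqref{eq:int2} with $\ve=1$. Integrating in time and using $y^p\le2e(z,y)$ gives \eqref{eq:int3}.
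\end{proof}

\subsection{Energy lemmas}
The first lemma justifies testing in the energy class. Its proof is the familiar mollification argument against the Lavrentiev phenomenon, cf.\ \cite{ELM,HO}, carried out in space only.

\begin{lemma}\label{lem:chain}
Let $v$ be a normalized solution, let $\ell$ be affine, and let $\Gamma\in C^2(\mr^N)$ have bounded Hessian. Then, for $f=v-\ell$ and $\psi\in C^1_0(Q_1)$,
\[
\iint_{Q_1}\Gamma(f)\psi_t\,dz=\iint_{Q_1}\cA(z,Dv)\cdot D\bigl(\psi\nabla\Gamma(f)\bigr)\,dz.
\]
This remains true if \eqref{eq:mub} is replaced by $\mu\ge0$ and $0\le b\in C^{\alpha,\alpha/2}$.
\end{lemma}

\begin{proof}
Let the subscript $\ve$ denote mollification in $x$ with an even kernel. Since $\partial_tf_\ve=\dv(\cA(\cdot,Dv))_\ve$ is locally integrable and $f_\ve$ is locally bounded, the chain rule yields
\[
\iint\Gamma(f_\ve)\psi_t\,dz=\iint\cA(z,Dv)\cdot g^\ve\,dz,\qquad g^\ve:=\bigl(D(\psi\nabla\Gamma(f_\ve))\bigr)_\ve.
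\]
Here $g^\ve\to D(\psi\nabla\Gamma(f))$ in $L^p$. Put $h:=1+|f|+|Df|$, and note that $h^p+bh^q\in L^1$ by \eqref{eq:int2}. With constants independent of $\ve$,
\[
|g^\ve|\le c\ve^{-1-\frac ns}\qquad\text{and}\qquad|g^\ve(x,t)|\le c\fint_{B_{2\ve}(x)}h(\cdot,t).
\]
The first bound and \eqref{eq:gap2} give $\ve^\alpha|g^\ve|^{q-p}\le c$. As $b(x,t)\le\inf_{B_{2\ve}(x)}b(\cdot,t)+c\ve^\alpha$, the second bound and Jensen's inequality then give
\[
|g^\ve|^p+b|g^\ve|^q\le c\fint_{B_{2\ve}(x)}(h^p+bh^q)(\cdot,t).
\]
The right-hand side converges in $L^1$ near the support of $\psi$. By Young's inequality the functions $\cA(\cdot,Dv)\cdot g^\ve$ are therefore equi-integrable, and Vitali's theorem allows us to let $\ve\to0$.
\end{proof}

\begin{lemma}\label{lem:cacc}
Let $v$ be a normalized solution with $[b]_\alpha\le\delta$, and let $P=D\ell$ satisfy $|P|\le M$. For $0<\rho<R\le1$ we have, with $c=c(M)$,
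\begin{multline*}
\operatorname*{ess\,sup}_{-\rho^2<t<0}\int_{B_\rho}|v-\ell|^2\,dx+\iint_{Q_\rho}W_P(z,|Dv-P|)\,dz\\
\le c\iint_{Q_R}\Bigl[e\Bigl(z,\frac{|v-\ell|}{R-\rho}\Bigr)+\delta^2\Bigr]dz.
\end{multline*}
Consequently, for $\theta\le\frac12$ and $\eta\in(0,1]$,
\begin{equation}\label{eq:cacc}
E_\theta(v,\ell)\le c\eta^{2-q}\fint_{Q_{2\theta}}\Bigl[e\Bigl(z,\frac{|v-\ell|}{\theta}\Bigr)+\delta^2\Bigr]dz+\eta^2,
\end{equation}
where the last term can be omitted if $|P|\ge\eta$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:chain} with $\Gamma(f)=|f|^2/2$ and $\psi=\phi(x)^q\chi(t)$. Here $\phi$ and $\chi$ are the usual cut-off functions between $Q_\rho$ and $Q_R$, and $\chi$ is also cut off at an arbitrary upper time. Subtracting the constant $\cA(0,P)$, we may replace the flux by
\[
\bigl[\cA(z,Dv)-\cA(z,P)\bigr]+(b(z)-b(0))\bB(P).
\]
Write $y=|Dv-P|$ and $w=q|v-\ell||D\phi|$. For the bracket we use \eqref{eq:mono} together with
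\[
(|P|+y)^{m-2}yw\,\phi^{q-1}\le\ve(|P|+y)^{m-2}y^2\phi^q+c(\ve,M)(w^2+w^m),\qquad m\in\{p,q\},
\]
which follows by separating the cases $w\le\ve y\phi$ and $w>\ve y\phi$. The remaining part of the flux is bounded by $c\delta|P|^{q-1}$. Since $|P|^{q-2}y^2\le c(M)W_P$, its contribution is at most $\ve W_P\phi^q+c(\ve,M)(\delta^2+w^2)$. Taking $\ve$ small proves the first estimate, and \eqref{eq:eW} then gives \eqref{eq:cacc}.
\end{proof}

\begin{lemma}\label{lem:start}
There is $K_0$ such that every normalized solution with $\|v\|_{s,Q_1}\le1$ satisfies $E_{1/2}(v,0)\le K_0$.
\end{lemma}

\begin{proof}
Let $g(\rho):=\iint_{Q_\rho}W_0(z,|Dv|)\,dz$. We have $e(z,y)\le c(1+y^q)$ and $y^p\le1+2W_0(z,y)$. Hence Lemma \ref{lem:cacc} with $\ell=0$ and \eqref{eq:int2} give
\[
\operatorname*{ess\,sup}_{-\rho^2<t<0}\int_{B_\rho}|v|^2\,dx+g(\rho)\le\frac{c}{(R-\rho)^q}\bigl(\ve g(R)+\ve^{-\beta}\bigr),\qquad\tfrac12\le\rho<R\le1.
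\]
With $\ve=(R-\rho)^q/(2c)$, the standard iteration lemma \cite[Lemma 6.1]{Gi} yields $g(\frac34)\le c$. We use the last display once more, with $\rho=\frac12$ and $R=\frac34$, and conclude by \eqref{eq:eW}.
\end{proof}

\section{Excess decay estimates}\label{sec:excess}

We use the following case of \cite[Corollary 4]{Si}. Let $1<m<\infty$. If $(w_j)$ is bounded in $L^m(-1,0;W^{1,m}(B_1))$ and $\partial_tw_j=\dv F_j$ with $(F_j)$ bounded in $L^1(Q_1)$, then $(w_j)$ is relatively compact in $L^m(Q_1)$.

\subsection{Near a nondegenerate affine map}
The first estimate holds for every $\mu\in[0,1]$ and does not use Definition \ref{def:phase}(2).

\begin{lemma}\label{lem:nondeg}
For every $M\ge1$ there are $\theta_1\in(0,\frac14)$ and $\ve_1,c_1>0$ with the following property. Suppose that $v\in\cS(\delta,\ve_1)$, $\frac12\le|D\ell|\le M+1$ and $h^2:=E_1(v,\ell)+\delta\le\ve_1$. Then there is an affine map $\ell'$ such that
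\[
|D\ell'-D\ell|\le c_1h\qquad\text{and}\qquad E_{\theta_1}(v,\ell')+\theta_1^\alpha\delta\le\tfrac12h^2.
\]
\end{lemma}

\begin{proof}
The constants $c_1$ and $\theta=\theta_1$ are chosen below in terms of $M$, with $\theta^\alpha\le\frac14$. If no $\ve_1$ works, there are counterexamples $v_j\in\cS(\delta_j,\kappa_j)$ and $\ell_j$ with $0<h_j\to0$ and $\kappa_j\to0$. We may assume that $P_j:=D\ell_j$ and $\mu_j$ converge. Then
\[
\mathbb A_j:=\mu_j\partial\bA(P_j)+(1-\mu_j)\partial\bB(P_j)
\]
converges to a tensor $\mathbb A$ which is bounded and positive definite, with constants depending only on $M$. The functions $w_j:=(v_j-\ell_j)/h_j$ are bounded in $L^2(-1,0;W^{1,2}(B_1))$ and solve
\[
\partial_tw_j=\dv F_j,\qquad F_j:=h_j^{-1}\bigl(\cA_j(z,Dv_j)-\cA_j(0,P_j)\bigr).
\]
Let $\eta\in(0,\frac14)$ and $y_j:=|Dv_j-P_j|$. Separating the cases $y_j\le\eta$ and $y_j>\eta$, we find
\[
h_j|F_j-\mathbb A_jDw_j|\le\omega(\eta)y_j+c(\eta,M)e_j(z,y_j)+c(M)\delta_j.
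\]
Here $\omega$ is a modulus of continuity of $|\partial\bA|$-valued increments, that is, a common modulus for $\partial\bA$ and $\partial\bB$ on $\{\frac14\le|\xi|\le M+2\}$. Since $\delta_j\le h_j^2$, it follows that $F_j-\mathbb A_jDw_j\to0$ in $L^1(Q_1)$.

Along a subsequence, $w_j\to w$ in $L^2(Q_1)$, where $w_t=\dv(\mathbb ADw)$ and $\|w\|_{L^2(Q_1)}\le c$. The interior estimates for systems with constant coefficients provide an affine map $\hat\ell$ with
\[
|D\hat\ell|\le c_1(M)\qquad\text{and}\qquad|w-\hat\ell|\le c(M)\theta^2\quad\text{in }Q_{2\theta}.
\]
We put $\ell_j':=\ell_j+h_j\hat\ell$. Letting first $j\to\infty$ and then $\ve\to0$ in \eqref{eq:int3}, we obtain
\[
h_j^{-2}\iint_{Q_1}b_j|v_j-\ell_j|^q\,dz\to0.
\]
If $p>2$, then \eqref{eq:int1} shows in the same way that $h_j^{-2}\iint_{Q_1}|v_j-\ell_j|^p\,dz\to0$. Both limits persist with $\ell_j'$ in place of $\ell_j$. Since $|D\ell_j'|\ge\frac14$ for large $j$, \eqref{eq:cacc} with $\eta=\frac14$ gives
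\[
\limsup_{j\to\infty}h_j^{-2}E_\theta(v_j,\ell_j')\le c(M)\fint_{Q_{2\theta}}\frac{|w-\hat\ell|^2}{\theta^2}\,dz\le c(M)\theta^2.
\]
We fix $\theta$ so that the right-hand side is less than $\frac14$. Then the conclusion holds for $v_j$ when $j$ is large, which is a contradiction.
\end{proof}

\subsection{When one phase dominates}

\begin{lemma}\label{lem:pure}
For every $K\ge1$ there is $M\ge1$ such that for each $\ve>0$ there are $\theta_2\in(0,\frac14)$ and $\ve_2>0$ with the following property. Suppose that $v\in\cS(\ve_2,\ve_2)$, $\min\{\mu,1-\mu\}\le\ve_2$, and $E_1(v,\ell_0)\le K$ for some constant map $\ell_0$. Then there is an affine map $\ell$ with $|D\ell|\le M$ and $E_{\theta_2}(v,\ell)\le\ve$.
\end{lemma}

\begin{proof}
Again $M$ and $\theta=\theta_2$ are chosen below, independently of the sequence that we consider. If no $\ve_2$ works, we take counterexamples $v_j,\ell_{0,j}$ with $\ve_2=1/j$ and put $f_j:=v_j-\ell_{0,j}$. Along a subsequence, one of the following holds uniformly on $Q_1$:
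\begin{enumerate}
\item $\mu_j\to1$ and $b_j\to0$. We then set $(\mathbf F,m,\beta_j)=(\bA,p,\mu_j)$ and $(\mathbf G,k,\gamma_j)=(\bB,q,b_j)$.
\item $\mu_j\to0$ and $b_j\to1$. We then set $(\mathbf F,m,\beta_j)=(\bB,q,b_j)$ and $(\mathbf G,k,\gamma_j)=(\bA,p,\mu_j)$.
\end{enumerate}
In both cases
\[
\partial_tf_j=\dv\bigl(\beta_j\mathbf F(Df_j)+R_j\bigr),\qquad R_j:=\gamma_j\mathbf G(Df_j),
\]
with $\beta_j\to1$ and $\gamma_j\to0$ uniformly, and $\gamma_j|Df_j|^k$ is bounded in $L^1$. By H\"older's inequality, $R_j\to0$ in $L^1$.

The sequence $(f_j)$ is bounded in $L^\infty(-1,0;L^2)$ and, by \eqref{eq:int1}, in $L^m(-1,0;W^{1,m})$. We may thus assume that
\[
f_j\to w\ \text{ and }\ Df_j\rightharpoonup Dw\ \text{ in }L^m(Q_1),\qquad\mathbf F(Df_j)\rightharpoonup F\ \text{ in }L^{\frac m{m-1}}(Q_1),
\]
where $w_t=\dv F$. Moreover,
\begin{equation}\label{eq:minor}
\iint_{Q_1}\gamma_j|f_j|^k\,dz\to0.
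\end{equation}
This follows from \eqref{eq:int3} in the first case and from $k<m$ in the second. Hence $|R_j||f_j|\to0$ in $L^1$.

Let $0\le\psi\in C_0^\infty(Q_1)$. We use Lemma \ref{lem:chain} for $f_j$ with $\Gamma(f)=|f|^2/2$, discard the term $\psi R_j\cdot Df_j\ge0$, and compare with the standard energy identity for $w$. This gives
\begin{align*}
\limsup_{j\to\infty}\iint\psi\,\mathbf F(Df_j)\cdot Df_j\,dz&\le\iint\Bigl[\tfrac12|w|^2\psi_t-F\cdot(w\otimes D\psi)\Bigr]dz\\
&=\iint\psi\,F\cdot Dw\,dz.
\end{align*}
By Minty's monotonicity argument, $F=\mathbf F(Dw)$. Also $\iint_{Q_1}|Dw|^m\,dz\le|Q_1|K$. Definition \ref{def:phase}(2) therefore provides $M\geq1$ and $\varpi$, which we take valid for both phases and which depend only on $K$.

Let $P$ be the limit of $Dw$ at the origin, so that $|P|\le M$. In $Q_{2\theta}$ we have
\[
|Dw-P|+|\mathbf F(Dw)-\mathbf F(P)|\le c(M)\varpi(2\theta).
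\]
Testing the system with a bump function in $x$ shows that a weighted mean of $w-Px$ over $B_{2\theta}$ oscillates in time by at most $c(M)\theta\varpi(2\theta)$. Hence there is an affine map $\ell$ with $D\ell=P$ and $|w-\ell|\le c(M)\theta\varpi(2\theta)$ in $Q_{2\theta}$. If $\varpi(2\theta)\le1$, then \eqref{eq:cacc} and \eqref{eq:minor} yield
\[
\limsup_{j\to\infty}E_\theta(v_j,\ell_{0,j}+\ell)\le c(M)\eta^{2-q}\varpi(2\theta)^2+\eta^2.
\]
We choose first $\eta$ and then $\theta$ so that the right-hand side is less than $\ve$. This is a contradiction.
\end{proof}

\subsection{A pointwise gradient bound}

\begin{proposition}\label{prop:point}
There are $\ve_*,c_*>0$ with the following property. Let $u$ be a weak solution to \eqref{eq:main}, let $Q_r(z_0)\subset\Omega_T$, and let $z_0$ be a Lebesgue point of $Du$ with respect to the parabolic metric. If $\lambda\ge1$ and $u_0\in\mr^N$ satisfy
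\begin{equation}\label{eq:small}
\|u-u_0\|_{s,Q_r(z_0)}\le\lambda r^{1+\frac ns}\qquad\text{and}\qquad[a]_\alpha r^\alpha\lambda^q\le\ve_*\Psi(z_0,\lambda),
\end{equation}
then $|Du(z_0)|\le c_*\lambda$.
\end{proposition}

\begin{proof}
We first fix the constants. Take $K\ge\max\{1,K_0\}$ so large that, for normalized solutions,
\begin{equation}\label{eq:K}
E_1(v,\ell)\le1\ \text{ and }\ |D\ell|\le1\quad\Longrightarrow\quad E_1(v,\ell(0))\le K.
\end{equation}
Let $M$ be given by Lemma \ref{lem:pure}, and let $\theta_1,\ve_1,c_1$ be given by Lemma \ref{lem:nondeg}. Choose $\ve\le\frac14$ with
\[
2\ve\le\ve_1\qquad\text{and}\qquad c_1\sqrt{2\ve}\sum_{k\ge0}2^{-k/2}\le\tfrac12.
\]
Let $\theta_2$ and $\ve_2\le\ve$ correspond to this $\ve$ in Lemma \ref{lem:pure}, and put $\ve_*:=\ve_2^3$.

Next we choose the gradient level. Let $\Lambda:=\lambda$ if $a(z_0)\lambda^{q-p}\le\ve_2$, and $\Lambda:=\ve_2^{-2/(q-p)}\lambda$ otherwise. In the second case $a(z_0)\Lambda^{q-p}\ge1/\ve_2$. So in both cases
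\[
\mu:=\frac{\Lambda^p}{\Psi(z_0,\Lambda)}\qquad\text{satisfies}\qquad\min\{\mu,1-\mu\}\le\ve_2.
\]
With $t_r:=r^2\Lambda^2/\Psi(z_0,\Lambda)\le r^2$ we define, on $Q_1$,
\[
v(x,t):=\frac{u(x_0+rx,t_0+t_rt)-u_0}{\Lambda r},\qquad b(x,t):=\frac{a(x_0+rx,t_0+t_rt)\Lambda^q}{\Psi(z_0,\Lambda)}.
\]
Then $v$ solves \eqref{eq:norm}. By \eqref{eq:small}, $\|v\|_{s,Q_1}\le1$ and $[b]_\alpha\le\ve_2^{-2}\ve_*=\ve_2$. Hence \eqref{eq:scale} gives $v_\rho\in\cS(\ve_2,\ve_2)$ for every $\rho\le1$, always with the same $\mu$.

Call a radius $\rho$ \emph{good} if $E_\rho(v,\ell_0)\le K$ for some constant map $\ell_0$. By Lemma \ref{lem:start}, $\rho=\frac12$ is good. If $\rho$ is good, Lemma \ref{lem:pure} applied to $v_\rho$ gives an affine map $\ell$ with $|D\ell|\le M$ and $E_{\theta_2\rho}(v,\ell)\le\ve$. There are two cases.
\begin{enumerate}
\item $|D\ell|\le1$. Then $\theta_2\rho$ is good by \eqref{eq:K}, and we repeat the step.
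\item $|D\ell|>1$. Then we apply Lemma \ref{lem:nondeg} successively at the radii $\rho_k:=\theta_1^k\theta_2\rho$, with $\delta=\theta_1^{k\alpha}\ve_2$. Starting from $\ell^{(0)}=\ell$, we obtain affine maps $\ell^{(k)}$ with
\[
E_{\rho_k}(v,\ell^{(k)})+\theta_1^{k\alpha}\ve_2\le2^{1-k}\ve,\qquad|D\ell^{(k+1)}-D\ell^{(k)}|\le c_1\sqrt{2\ve}\,2^{-k/2}.
\]
The choice of $\ve$ keeps $|D\ell^{(k)}|$ in $[\frac12,M+1]$, so the lemma applies at every step.
\end{enumerate}
Whether or not the second case ever occurs, we have $\fint_{Q_\rho}|Dv|\,dz\le\sqrt K+M+2$ along a sequence $\rho\to0$. In the original variables these cylinders shrink to $z_0$ with fixed eccentricity in the parabolic metric. Therefore $|Du(z_0)|\le(\sqrt K+M+2)\Lambda$.
\end{proof}

\section{Self-similar profiles}\label{sec:profile}

Let $\gamma\in\mc$, and let $k=k(r)\ge0$ be smooth. For $t<0$, the function
\begin{equation}\label{eq:ansatz}
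u(x,t)=|t|^{-\gamma}f\bigl(|x|/|t|^{\frac12}\bigr)
\end{equation}
solves $u_t=\dv\bigl((\zeta+k(|x|/|t|^{1/2}))Du\bigr)$ if and only if
\begin{equation}\label{eq:ode}
r^{1-n}\bigl(r^{n-1}(\zeta+k)f'\bigr)'=\tfrac r2f'+\gamma f.
\end{equation}
Where $k=0$, the substitution $f(r)=F(r^2/(4\zeta))$ leads to Kummer's equation
\[
yF''+\bigl(\tfrac n2-y\bigr)F'-\gamma F=0.
\]
We need two of its solutions, see \cite[\S\S13.2, 13.3, 13.7]{DLMF}. The first is the entire function
\[
\KM_\gamma(y)=\sum_{j\ge0}\frac{(\gamma)_j}{(n/2)_j}\frac{y^j}{j!},
\]
which is of exponential type. As $y\to\infty$ with $|\arg y|\le\pi/4$, and uniformly for $|\gamma|\le\frac12$,
\begin{equation}\label{eq:Masym}
\frac{\KM_\gamma(y)}{\Gamma(\frac n2)}=\frac{e^yy^{\gamma-\frac n2}}{\Gamma(\gamma)}\bigl(1+O(|y|^{-1})\bigr)+\frac{e^{i\pi\gamma}y^{-\gamma}}{\Gamma(\frac n2-\gamma)}\bigl(1+O(|y|^{-1})\bigr),
\end{equation}
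where $\Gamma$ now denotes the gamma function. The second is Tricomi's function $\KU_\gamma$, which is holomorphic in $\{\re y>0\}$. As $y\to\infty$ in this half-plane,
\begin{equation}\label{eq:Uasym}
\KU_\gamma(y)=y^{-\gamma}\bigl(1+O(|y|^{-1})\bigr),\qquad\KU_\gamma'(y)=-\gamma y^{-\gamma-1}\bigl(1+O(|y|^{-1})\bigr).
\end{equation}
The device of this section is to prescribe $\gamma$ and to treat $\zeta$ as the unknown.

\subsection{The cavity problem}

\begin{lemma}\label{lem:cavity}
Let $\re\gamma<n/4$ and $\im\gamma\ne0$. Then there is $\zeta_0$ with
\[
\re\zeta_0>0,\qquad\im\zeta_0\ne0,\qquad\KM_\gamma\bigl(1/(4\zeta_0)\bigr)=0.
\]
Moreover, for every $\vartheta>0$ there is $\tau>0$ such that, for $\gamma=i\tau$, one can take $|\arg\zeta_0|<\vartheta$.
\end{lemma}

\begin{proof}
If $\KM_\gamma$ had no zeros, Hadamard's theorem would give $\KM_\gamma(y)=e^{\kappa y}$ for some $\kappa\in\mc$. Comparing the coefficients of $y$ and $y^2$ would force $\gamma\in\{0,n/2\}$. So $\KM_\gamma$ has a zero, which is different from $0$.

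Let $1/(4\zeta_0)$ be any zero, and put $f(x):=\KM_\gamma(|x|^2/(4\zeta_0))$. Then
\[
\zeta_0\Delta f=\tfrac12x\cdot Df+\gamma f\quad\text{in }B_1,\qquad f=0\quad\text{on }\partial B_1,\qquad f(0)=1.
\]
Multiplying by $\bar f$ and taking real parts, we get
\[
\re\zeta_0\int_{B_1}|Df|^2\,dx=\Bigl(\frac n4-\re\gamma\Bigr)\int_{B_1}|f|^2\,dx>0.
\]
If $\zeta_0$ were real, we would have $\zeta_0\dv(\varrho Df)=\gamma\varrho f$ with $\varrho=e^{-|x|^2/(4\zeta_0)}>0$. Then $\gamma$ would be real, contrary to the assumption.

For the last assertion, let $X\to\infty$ and $\gamma=iX^{n/2}e^{-X}/\Gamma(\frac n2)$. Since $1/\Gamma(\gamma)=\gamma(1+o(1))$, \eqref{eq:Masym} gives
\[
\KM_\gamma(X+w)\to1+ie^w\qquad\text{locally uniformly in }w\in\mc.
\]
By Hurwitz's theorem, $\KM_\gamma$ has a zero $X+\frac{i\pi}2+o(1)$, whose argument tends to $0$.
\end{proof}

\subsection{A wall of finite conductivity}

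\begin{lemma}\label{lem:wall}
Let $\gamma$ and $\zeta_0$ be as in Lemma \ref{lem:cavity}. There exist $\zeta$ arbitrarily close to $\zeta_0$, a number $R>1$, a smooth function $k\ge0$ supported in $[1,R]$, and a solution $f$ of \eqref{eq:ode} on $(0,\infty)$ such that
\begin{enumerate}
\item $f(r)=\KM_\gamma(r^2/(4\zeta))$ for $r\le1$,
\item $f'\ne0$ on $[1,R]$,
\item $f(r)$ is a constant multiple of $\KU_\gamma(r^2/(4\zeta))$ for $r\ge R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be a small closed disc centered at $\zeta_0$ and contained in $\{\re\zeta>0,\ \im\zeta\ne0\}$. In terms of the flux $\Phi:=r^{n-1}(\zeta+k)f'$, equation \eqref{eq:ode} reads
\begin{equation}\label{eq:sys}
f'=\frac{r^{1-n}\Phi}{\zeta+k},\qquad\Phi'=\frac{r\Phi}{2(\zeta+k)}+\gamma r^{n-1}f.
\end{equation}
Condition (1) prescribes the initial values
\[
f(1)=f_1(\zeta):=\KM_\gamma\bigl(1/(4\zeta)\bigr),\qquad\Phi(1)=\Phi_1(\zeta):=\tfrac12\KM_\gamma'\bigl(1/(4\zeta)\bigr).
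\]
These two holomorphic functions have no common zero, by uniqueness for Kummer's equation. For large $R$, condition (3) is equivalent to $\Phi(R)=h_R(\zeta)f(R)$. Here, by \eqref{eq:Uasym}, the function
\[
h_R(\zeta):=\frac{R^n}2\,\frac{\KU_\gamma'}{\KU_\gamma}\Bigl(\frac{R^2}{4\zeta}\Bigr)=-2\gamma\zeta R^{n-2}\bigl(1+O(R^{-2})\bigr)
\]
is holomorphic on $\mathcal D$, and the error term is uniform there.

We first consider a perfectly conducting wall, that is, we replace $1/(\zeta+k)$ by $0$ on $(1,R)$. The solution of \eqref{eq:sys} is then
\[
f_\infty\equiv f_1,\qquad\Phi_\infty(r)=\Phi_1+\gamma f_1\frac{r^n-1}n.
\]
Set $\Delta_\infty(\zeta):=\Phi_\infty(R)-h_Rf_1$. As $R\to\infty$,
\[
\frac n{\gamma R^n}\Delta_\infty\to f_1\qquad\text{uniformly on }\mathcal D.
\]
Since $f_1(\zeta_0)=0$ and $f_1\not\equiv0$, Hurwitz's theorem shows that for large $R$ the function $\Delta_\infty$ has an isolated zero $\zeta_R$, with $\zeta_R\to\zeta_0$. We have $f_1(\zeta_R)\ne0$, for otherwise also $\Phi_1(\zeta_R)=0$. At $\zeta=\zeta_R$ and for $1\le r\le R$,
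\[
\frac{\Phi_\infty(r)}{\gamma f_1}=\frac{h_R}\gamma-\frac{R^n-r^n}n.
\]
The imaginary part of the right-hand side equals $-2R^{n-2}(\im\zeta_R+O(R^{-2}))$, which is nonzero for large $R$. We fix such an $R$ with $\zeta_R$ in the interior of $\mathcal D$. Then $\Phi_\infty\ne0$ on $[1,R]$ at $\zeta=\zeta_R$.

Now let $\chi$ be smooth, positive on $(1,R)$ and zero elsewhere, and take $k=j\chi$ with $j\in\mathbb N$. By dominated convergence, $1/(\zeta+j\chi)\to0$ in $L^1(1,R)$, uniformly for $\zeta\in\mathcal D$. By Gronwall's inequality, the solutions $(f_{(j)},\Phi_{(j)})$ of \eqref{eq:sys} with initial values $(f_1,\Phi_1)$ converge to $(f_\infty,\Phi_\infty)$ uniformly on $[1,R]\times\mathcal D$. They are holomorphic in $\zeta$. So Hurwitz's theorem gives zeros $\zeta_j\to\zeta_R$ of $\Phi_{(j)}(R)-h_Rf_{(j)}(R)$. For $\zeta=\zeta_j$ and large $j$, the flux $\Phi_{(j)}$ does not vanish on $[1,R]$, and all three conditions hold.
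\end{proof}

\section{Oscillation reduction for the prototype}\label{sec:osc}

In this section $p=2$, $q=2+\alpha$ and $s=\infty$. As in Caffarelli's treatment of diagonal systems \cite{Ca}, we shrink the range of $u$ by means of the subsolutions $|u-\xi|^2$. The weight $1+a|Du|^{q-2}$ is unbounded, but the strict convexity of $|u-\xi|^2$ compensates for this. We write $\mathcal K(Q)$ for the essential range of $u$ on $Q$, which is a compact set.

\begin{lemma}\label{lem:osc}
Let $u$ be a weak solution to \eqref{eq:proto} in $Q_1$ with $|u|\le L$ and $0\le a\le L$. There are $\eta_0=\eta_0(n,N,q,L)>0$ and a point $\xi^*\in\mathcal K(Q_1)$ such that
\[
\operatorname{dist}\bigl(\xi^*,\mathcal K(Q_{1/4})\bigr)\ge\eta_0\operatorname{diam}\mathcal K(Q_1).
\]
\end{lemma}

\begin{proof}
Assume that $d:=\operatorname{diam}\mathcal K(Q_1)>0$. Cover $\mathcal K(Q_1)$ by $c(N)$ balls of radius $d/4$ centered in $\mathcal K(Q_1)$. For one of the centers $\xi$, the set
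\[
S:=\{z\in B_{1/2}\times(-1,-\tfrac14):|u(z)-\xi|\le d/4\}
\]
has measure at least $1/c(n,N)$. Let $\xi^*$ be a point of $\mathcal K(Q_1)$ farthest from $\xi$, and let $M:=|\xi^*-\xi|\in[d/2,2L]$. For $0<\eta\le M^2$ put
\[
v:=M^2-|u-\xi|^2+\eta,\qquad g:=1+\log\frac{2M^2}v,\qquad\varkappa:=1+a|Du|^{q-2}.
\]
Then $g\ge1$ in $Q_1$ and $g\le2$ on $S$. For $m\ge1$, the function $g^m$ is a smooth function of $u$ on the closed ball $\overline B_M(\xi)$. Hence Lemma \ref{lem:chain} gives, in the sense of distributions,
\[
\partial_tg^m-\dv(\varkappa Dg^m)=-m(m-1)g^{m-2}\varkappa|Dg|^2-mg^{m-1}\varkappa\Bigl(|Dg|^2+\frac{2|Du|^2}v\Bigr).
\]
Note that $2/v\ge c_0:=(2L)^{-2}$. For a cut-off function $\phi=\phi(x)$ with $0\le\phi\le1$, two applications of Young's inequality give
\begin{align*}
q\varkappa|Dg||D\phi|\phi^{q-1}&\le\tfrac12\varkappa|Dg|^2\phi^q+c|D\phi|^2+ca|Du|^{q-2}\phi^{q-2}|D\phi|^2\\
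&\le\tfrac12\varkappa|Dg|^2\phi^q+c_0a|Du|^q\phi^q+c\bigl(|D\phi|^2+|D\phi|^q\bigr).
\end{align*}
Testing with $\phi^q$, we therefore obtain
\begin{multline}\label{eq:log}
\frac d{dt}\int g^m\phi^q\,dx+m\int\Bigl[(m-1)g^{m-2}+\tfrac12g^{m-1}\Bigr]|Dg|^2\phi^q\,dx\\
\le cm\int g^{m-1}\bigl(|D\phi|^2+|D\phi|^q\bigr)\,dx,
\end{multline}
where $c=c(n,q,L)$ is independent of $m$ and $\eta$. The rest of the proof follows Moser \cite{Mos}.

For $m\ge2$ and $\frac14\le\rho<R\le\frac12$, \eqref{eq:log} and a cut-off in time yield
\[
\operatorname*{ess\,sup}_{-\rho^2<t<0}\int_{B_\rho}g^m\,dx+\iint_{Q_\rho}|Dg^{\frac m2}|^2\,dz\le\frac{cm}{(R-\rho)^q}\iint_{Q_R}g^m\,dz.
\]
By the parabolic Sobolev inequality and Moser's iteration,
\begin{equation}\label{eq:sup}
\operatorname*{ess\,sup}_{Q_{1/4}}g\le c\|g\|_{L^2(Q_{1/2})}.
\end{equation}

Next take $m=1$, and let $\phi\in C_0^\infty(B_1)$ be radially nonincreasing with $\phi=1$ on $B_{1/2}$. Let $\bar g(t)$ be the mean of $g(\cdot,t)$ with respect to $\phi^q\,dx$. It is absolutely continuous. By \eqref{eq:log} and the weighted Poincar\'e inequality $\int|g-\bar g|^2\phi^q\,dx\le c\int|Dg|^2\phi^q\,dx$ of \cite[Lemma 3]{Mos},
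\begin{equation}\label{eq:ricc}
\bar g'+c^{-1}\int|g-\bar g|^2\phi^q\,dx\le c.
\end{equation}
Thus $Y(t):=\bar g(t)-2-c(t+1)$ is nonincreasing and satisfies $Y'\le-c^{-1}|S_t|Y_+^2$, where $S_t$ is the time slice of $S$. Integrating over $(-1,-\frac14)$ gives $Y(-\frac14)\le c/|S|$. So $\bar g\le c$ on $(-\frac14,0)$. Integrating \eqref{eq:ricc} over this interval, we get $\|g\|_{L^2(Q_{1/2})}\le c$.

By \eqref{eq:sup}, $g\le c$ in $Q_{1/4}$, uniformly in $\eta$. Letting $\eta\to0$, we find $\eta_0>0$ with $|u-\xi|\le(1-2\eta_0)M$ in $Q_{1/4}$. Hence $\operatorname{dist}(\xi^*,\mathcal K(Q_{1/4}))\ge2\eta_0M\ge\eta_0d$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Given $\Omega'\Subset\Omega$ and $t_1\in(0,T)$, we fix $r_0\le1$ such that $Q_{r_0}(z_0)\subset\Omega_T$ for all $z_0\in\Omega'\times(t_1,T)$. Almost every such $z_0$ is a Lebesgue point of $Du$. For Theorems \ref{thm:lip} and \ref{thm:proto} it therefore suffices to verify \eqref{eq:small} with $\lambda$ bounded independently of $z_0$.

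\subsection{Proof of Theorem \ref{thm:lip}}
In case (2) we take $s=\infty$. In both cases \eqref{eq:gap2} holds, and we set
\[
\omega_u(r):=\sup_{z_0\in\Omega'\times(t_1,T)}\|u\|_{s,Q_r(z_0)},\qquad\lambda:=\max\bigl\{1,\omega_u(r)r^{-1-\frac ns}\bigr\},\qquad r\le r_0.
\]
The first condition in \eqref{eq:small} holds with $u_0=0$. As for the second one,
\[
\frac{r^\alpha\lambda^q}{\Psi(z_0,\lambda)}\le r^\alpha\lambda^{q-p}=\max\Bigl\{r^\alpha,\ \omega_u(r)^{q-p}\,r^{\alpha-(q-p)(1+\frac ns)}\Bigr\}.
\]
In case (1), the set $\{u(\cdot,t):0\le t\le T\}$ is compact in $L^s(\Omega,\mr^N)$, so $\omega_u(r)\to0$ as $r\to0$, while the last exponent of $r$ is nonnegative. In case (2), $\omega_u$ is bounded and that exponent is positive. In either case the right-hand side tends to $0$ as $r\to0$. We fix $r$ small enough and apply Proposition \ref{prop:point}. \qed

\subsection{Proof of Theorem \ref{thm:blow}}
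Let $\gamma=\frac\sigma2+i\tau$ with $\tau\ne0$, so that $\re\gamma<n/4$. Take $\zeta,R,k,f$ from Lemma \ref{lem:wall}, with $\re\zeta>0$, and define $u$ by \eqref{eq:ansatz}. Then $u$ is smooth for $t<0$, and
\[
u(0,t)=|t|^{-\gamma},\qquad|Du(x,t)|=|t|^{-\frac{1+\sigma}2}\bigl|f'\bigl(|x|/|t|^{\frac12}\bigr)\bigr|.
\]
In particular, $Du$ is unbounded near the origin. Since $f'\ne0$ on $[1,R]$, the function $a_0:=k|f'|^{2-q}$, extended by zero, is smooth and nonnegative. We define
\[
a(x,t):=|t|^{\frac{(1+\sigma)(q-2)}2}a_0\bigl(|x|/|t|^{\frac12}\bigr).
\]
Then $a|Du|^{q-2}=k(|x|/|t|^{1/2})$, so $u$ solves \eqref{eq:complex} classically for $t<0$.

Since $(1+\sigma)(q-2)\ge\alpha$, we have for $-1<t<0$
\[
a\le c|t|^{\frac\alpha2},\qquad|Da|\le c|t|^{\frac{\alpha-1}2},\qquad|a_t|\le c|t|^{\frac\alpha2-1}.
\]
Consider two points at parabolic distance $d$. If both satisfy $|t|\ge d^2$, the derivative bounds show that the values of $a$ differ by at most $cd^\alpha$. Otherwise both satisfy $|t|\le2d^2$, and the first bound gives the same conclusion. Thus $a\in C^{\alpha,\alpha/2}$.

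With $\varrho:=|x|+|t|^{1/2}$, Lemma \ref{lem:wall}(3) and \eqref{eq:Uasym} yield
\[
|u|\le c\varrho^{-\sigma},\qquad\Psi(z,|Du|)\le c|Du|^2\le c\varrho^{-2-2\sigma}.
\]
The last function is integrable on $B_1\times(-1,0)$ because $\sigma<n/2$. Near any point $(x,0)$ with $x\ne0$, $u$ is a bounded solution of $u_t=\zeta\Delta u$, so it is smooth up to $t=0$ there. By dominated convergence, $u\in C([-1,0];L^s(B_1))$ for every finite $s$ with $s\sigma<n$, and in particular for $s=2$. Hence $u$ is a weak solution.

Under the assumption of (1) we have $(1+n/s)(q-2)>\alpha$, so we can choose $\sigma\in(0,n/s)$ with $(1+\sigma)(q-2)\ge\alpha$. For (2) we take $\sigma=0$ and choose $\tau$ by the last assertion of Lemma \ref{lem:cavity}. Then $u$ is bounded, and $u(0,t)=|t|^{-i\tau}$ has no limit as $t\to0$. \qed

\subsection{Proof of Theorem \ref{thm:proto}}
We use Proposition \ref{prop:point} with $s=\infty$. Choose $\ve>0$ with $[a]_\alpha\ve^\alpha\le\ve_*$, and assume without loss of generality that $r_0\le\ve$. Let $\eta_0$ be given by Lemma \ref{lem:osc} for $L:=\|u\|_{L^\infty}+1+[a]_\alpha$. Let $k_0$ be the largest number of points in $\overline B_L\subset\mr^N$ with mutual distances at least $\eta_0\ve$, and put $r:=4^{-k_0}r_0$. We distinguish two cases.

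\emph{Case 1: $a(z_0)\le r^\alpha$.} For $\rho\in[r,r_0]$, the function $u(x_0+\rho x,t_0+\rho^2t)$ solves \eqref{eq:proto} in $Q_1$ with the coefficient $\rho^{-\alpha}a(x_0+\rho x,t_0+\rho^2t)\le L$. Let $\mathcal K_j:=\mathcal K(Q_{4^{-j}r_0}(z_0))$, and suppose that $\operatorname{diam}\mathcal K_{k_0}>\ve$. Since these sets are nested, Lemma \ref{lem:osc} provides points $\xi_j\in\mathcal K_j$ with
\[
\operatorname{dist}(\xi_j,\mathcal K_{j+1})\ge\eta_0\ve,\qquad0\le j\le k_0.
\]
These are $k_0+1$ points with mutual distances at least $\eta_0\ve$, which is impossible. Hence $\operatorname{diam}\mathcal K_{k_0}\le\ve$, and \eqref{eq:small} holds with $\lambda=\ve/r$ and any $u_0\in\mathcal K_{k_0}$.

\emph{Case 2: $a(z_0)>r^\alpha$.} Choose $r'\le r_0$ with $[a]_\alpha(r')^\alpha\le\ve_*r^\alpha$, and put $\lambda:=L/r'$. Then
\[
[a]_\alpha(r')^\alpha\lambda^q\le\ve_*a(z_0)\lambda^q,
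\]
so \eqref{eq:small} holds on $Q_{r'}(z_0)$ with $u_0=0$.

In both cases $\lambda$ does not depend on $z_0$, and the proof is complete. \qed

\end{document}
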